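\documentclass[a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\begin{document}
\title{Renormalization of the stochastic $p$-Laplace equation with space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the $p$-Laplace evolution equation on the torus $\T^d$ for $p>2$ and $d\geq1$. The initial datum is random and integrable, and the forcing is space-time white noise mollified at scale $\eps$. If the $p$-Laplacian is multiplied by $\eps^{d(p-2)/2}$, the solutions converge as $\eps\to0$ to the solution of a linear stochastic heat equation driven by the same noise. Its diffusion matrix is constant and positive definite, so the noise removes both the nonlinearity and the degeneracy. Without this factor, the solution started from zero converges to a spatially constant Brownian motion. The proof is based on the homogenization of the linearized equation, whose coefficients are neither bounded nor uniformly elliptic.
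\end{abstract}

\section{Introduction}
\subsection{Motivation of the study}
The $p$-Laplace equation with additive noise is a basic example in the theory of monotone SPDEs. It is well-posed if the initial datum is square integrable and the covariance of the noise has finite trace (see \cite{KR}, \cite{LR}). Sapountzoglou and Zimmermann \cite{SZ} weakened the first condition and constructed renormalized solutions for $L^1$-initial data (see \cite{SZ2} for multiplicative noise). They also recall a second meaning of renormalization, which belongs to rough noise (see \cite{GIP}, \cite{Hai}): one mollifies the noise and adjusts the equation so that the solutions converge.

This suggests the question of what the $p$-Laplace equation with space-time white noise is. The trace of the noise equals the rate of energy dissipation, so $\nabla u$ cannot be $p$-integrable and $|\nabla u|^{p-2}\nabla u$ has no evident meaning. The equation is supercritical in every dimension, including $d=1$, and is therefore outside the scope of \cite{GIP} and \cite{Hai}. The theory of \cite{OW} for nonlinearities in the gradient needs uniform ellipticity and a noise for which $\nabla u$ is H\"older continuous. The result of \cite{DGG} on white noise concerns the one-dimensional porous medium equation, where the nonlinearity acts on $u$ itself.

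The closest results concern gradient interface models on the lattice. For uniformly convex potentials, Gaussian fluctuations were proved by Naddaf and Spencer \cite{NS} and, for the equilibrium dynamics, by Giacomin, Olla and Spohn \cite{GOS}. Andres and Taylor \cite{AT} removed the upper ellipticity bound for the Gibbs measure in $d\geq3$, and Dario \cite{Da} obtained the hydrodynamic limit for degenerate potentials. These models are reversible and have explicit invariant measures. An explicit invariant measure is also central to the Gaussian limit of the Burgers equation in \cite{CGT}. For equations in the continuum with smooth noise, Cardaliaguet, Dirr and Souganidis \cite{CDS} proved a law of large numbers under uniform ellipticity.

Here we answer the question for all $p>2$ and all $d\geq1$. To our knowledge, this is the first identification of the white noise limit for a degenerate equation that is nonlinear in the gradient. The proof uses neither reversibility nor an explicit invariant measure, and the process is not started in equilibrium.

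As in \cite{NS} and \cite{GOS}, we reduce the problem to the homogenization of a linearized equation. Two obstacles appear that are absent in those works. Firstly, the linearized coefficients vanish where $\nabla u=0$, and a persistent hypersurface of such points could block the diffusion. We show that the noise destroys such obstructions quickly. The idea of recovering ellipticity by waiting goes back to \cite{MO} and is used on the lattice in \cite{BR} and \cite{Da}; in the continuum we need a different mechanism, based on intrinsic scaling. Secondly, we have no uniqueness theory for weak solutions of the linearized equation. We replace it by a uniform differentiability property of the solution with respect to the noise.

\subsection{Statement of the problem}
Let $p>2$, $d\geq1$, $T\geq1$, and let $W$ be a cylindrical Wiener process on $L^2(\T^d)$, $\T^d=\R^d/\mathbb{Z}^d$, on a stochastic basis $(\Omega,\mathcal{F},\P,(\mathcal{F}_t))$. Let $\rho\in C_c^\infty(B_1)$ be nonnegative with integral one, and set $\rho_\eps=\eps^{-d}\rho(\cdot/\eps)$. For $\kappa_\eps>0$ and an $\mathcal{F}_0$-measurable $u_0\in L^1(\Omega\times\T^d)$ we consider
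\begin{equation}\label{eq}
du_\eps-\kappa_\eps\dv(|\nabla u_\eps|^{p-2}\nabla u_\eps)\,dt=\rho_\eps*dW\quad\text{in }(0,T)\times\T^d,\qquad u_\eps(0)=u_0.
\end{equation}
For square integrable $u_0$ there is a unique strong solution, and the solution map is a pathwise contraction in $L^1(\T^d)$. For integrable $u_0$, we define $u_\eps$ as the limit of strong solutions, which is the construction of renormalized solutions in \cite{SZ}.

Our main result, Theorem \ref{main}, states that for $\kappa_\eps=\eps^{d(p-2)/2}$ and $s>d/2$,
\[u_\eps\to u\quad\text{in }L^1(\Omega;\mathcal{C}([0,T];H^{-s}(\T^d))),\]
where
\begin{equation}\label{she}
du-\dv(\bar a\nabla u)\,dt=dW,\qquad u(0)=u_0,
\end{equation}
and $\bar a$ is a symmetric positive definite matrix depending only on $d$, $p$, $\rho$. Theorem \ref{triv} shows that the limit is trivial for $\kappa_\eps=1$, a phenomenon known for the Allen--Cahn equation from \cite{HRW}. The singular range $1<p<2$ and Dirichlet boundary conditions are not covered.

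In Section 2 we rescale \eqref{eq} and differentiate the solution with respect to the noise. Section 3 shows that the gradient does not remain degenerate for long. In Section 4 we prove local convergence of the gradient to a stationary field, and in Section 5 we extend it to the derivatives. Section 6 contains the homogenization result, from which the two theorems follow in Sections 7 and 8. Two deterministic lemmas are proved in the Appendix.

\section{Strong solutions and their derivatives}
We set $A(\xi)=|\xi|^{p-2}\xi$ and $V(\xi)=|\xi|^{(p-2)/2}\xi$, and recall that
\begin{equation}\label{AV}
\begin{gathered}
(A(\xi)-A(\xi'))\cdot(\xi-\xi')\asymp|V(\xi)-V(\xi')|^2\asymp(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2,\\
|A(\xi)-A(\xi')|\lesssim(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|.
\end{gathered}
\end{equation}
Constants depend on $d,p,\rho$ and, from Section 4 on, also on $T$. For $z=(t,x)$ we write $Q_r^\lambda(z)=(t-\lambda^{2-p}r^2,t)\times B_r(x)$ and $Q_r=Q_r^1$, and we omit $z$ if $z=0$. We use the normalized norms $[F]_{q,Q}=(\fint_Q|F|^q)^{1/q}$.

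Let $L=1/\eps$ and $\T_L=\R^d/L\mathbb{Z}^d$. If $\kappa_\eps=\eps^{d(p-2)/2}$ and $u_0=0$, the substitution $u_\eps(t,x)=L^{d/2-1}U(L^2t,Lx)$ transforms \eqref{eq} into
\begin{equation}\label{micro}
dU-\dv A(\nabla U)\,dt=\rho*dW\quad\text{in }\Sigma:=(0,S)\times\T_L,\qquad U(0)=0,
\end{equation}
where $S=TL^2$ and $W$ now denotes the rescaled noise. We study \eqref{micro} for large $L$ and $L^2\leq S\leq L^{d+3}$. All functions are extended periodically in space and by zero to negative times.

The law of $U$ is invariant under spatial translations and under $U\mapsto-U$. The It\^o formula gives
\[\|U(t)\|_2^2+2\int_0^t\!\!\int_{\T_L}|\nabla U|^p=\|\rho\|_2^2\,tL^d+2\int_0^t(U,\rho*dW),\]
and the martingale has variance $\lesssim t^2L^d$. Hence
\begin{equation}\label{energy}
\E\int_0^t\!\!\int_{\T_L}|\nabla U|^p\lesssim tL^d,\qquad\P(\Omega_L)\to1,\quad\text{where }\Omega_L:=\Big\{\fint_\Sigma|\nabla U|^p\leq\|\rho\|_2^2\Big\}.
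\end{equation}

Since $U-\rho*W$ solves a deterministic monotone problem, $U=U(W)$ is a Borel function defined for every path of the noise. For $h\in\HH:=L^2(\Sigma)$ we write $W+h$ for the path $W+\int_0^\cdot h$. The difference $U(W+h)-U(W)$ solves an equation with source $\rho*h$ and without noise. Testing it with itself yields
\begin{equation}\label{lip}
\sup_t\|U(W+h)-U(W)\|_2+\|V(\nabla U(W+h))-V(\nabla U(W))\|_{L^2(\Sigma)}\lesssim\int_0^S\|h\|_2\,dt.
\end{equation}

We use the following Gaussian facts (see \cite{Bo}, Sections 2.4, 4.5, 5.5, 5.11, and \cite{Pi}). Let $F$ be a Borel map into a separable Hilbert space with $\|F(W+h)-F(W)\|\leq K\|h\|_\HH$. Then, almost surely, the directional derivative $D_hF$ exists in norm for all $h\in\HH$ and is linear in $h$. If $F$ is real valued, then
\begin{equation}\label{gauss}
\P(|F-\E F|>r)\leq2e^{-r^2/2K^2},\qquad\E|F-\E F|^n\leq C_n\,\E\sup_{\|h\|_\HH\leq1}|D_hF|^n\quad(n\geq2).
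\end{equation}
Finally, for every measurable $F\geq0$ the Cameron--Martin theorem gives
\begin{equation}\label{CM}
\E F(W+h)\leq e^{\|h\|_\HH^2/2}(\E F(W)^2)^{1/2}.
\end{equation}

By \eqref{lip}, almost surely and for all $h\in\HH$, we can define
\[w^h=D_hU,\qquad v^h=D_hV(\nabla U),\qquad J^h=D_hA(\nabla U),\qquad m^h=|\nabla U|^{(p-2)/2}|v^h|,\]
and we set $f^h=\rho*h$. The first two derivatives exist in $L^2(\Sigma)$. The third one exists in $L^{p'}(\Sigma)$ and equals $\mathcal{A}'(V(\nabla U))v^h$, because $A=\mathcal{A}\circ V$ with the $\mathcal{C}^1$-map $\mathcal{A}(y)=|y|^{1-2/p}y$. In particular,
\begin{equation}\label{Jm}
|J^h|\lesssim m^h,\qquad[m^h]_{p',Q}\leq[\nabla U]_{p,Q}^{(p-2)/2}[v^h]_{2,Q},\qquad\|v^h\|_{L^2(\Sigma)}\lesssim\int_0^S\|h\|_2\,dt.
\end{equation}

\begin{lemma}\label{lin}
Almost surely, the following holds for all $h\in\HH$, whose index we omit. We have $\partial_tw=\dv J+f$ and $w(0)=0$. Moreover:
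\begin{itemize}
\item[(i)] For $b\in\R$, $k>0$ and $0\leq\zeta\in C_c^\infty((-\infty,S)\times\T_L)$,
\[\iint_{\{|w-b|<k\}}|v|^2\zeta\lesssim k\iint\big(|w-b||\partial_t\zeta|+|J||\nabla\zeta|+|f|\zeta\big).\]
\item[(ii)] For almost all $t'<t$, and also for $t'=0$, all $b\in\R$ and all $0\leq\zeta\in C^\infty(\T_L)$,
\[\int|w(t)-b|\zeta\leq\int|w(t')-b|\zeta+\int_{t'}^t\!\!\int\big(|J||\nabla\zeta|+|f|\zeta\big).\]
\item[(iii)] If $|\nabla U|\geq\lambda>0$ a.e.\ in a cylinder, then $w$ has a weak gradient there, and $|\nabla w|\lesssim\lambda^{2-p}m$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $w_\delta,v_\delta,J_\delta$ be the difference quotients. Then $\partial_tw_\delta=\dv J_\delta+f$, and $J_\delta\cdot\nabla w_\delta\gtrsim|v_\delta|^2$ by \eqref{AV}. We test with $T_k(w_\delta-b)\zeta$, where $T_k$ is the truncation at level $k$. Letting $\delta\to0$ and using Fatou's lemma gives (i). Dividing by $k$ and letting first $k\to0$ and then $\delta\to0$ gives (ii). Assertion (iii) follows from $|\nabla w_\delta|\lesssim|\nabla U|^{1-p/2}|v_\delta|$.
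\end{proof}

\section{Nondegeneracy of the gradient}
The scaling
\begin{equation}\label{scal}
U\mapsto(\lambda r)^{-1}U(t+\lambda^{2-p}r^2\,\cdot\,,\,x+r\,\cdot\,)
\end{equation}
maps $Q_r^\lambda(t,x)$ to $Q_1$ and preserves the $p$-Laplace equation. We denote by $|\cdot|_{1/2}$ the H\"older seminorm of order $1/2$ for the parabolic distance. In the next two lemmas, $U$, $Y$, $Z$ are deterministic functions in $L^p_tW^{1,p}_x$. The proofs are given in the Appendix.

\begin{lemma}\label{flat}
There is $\eta\in(0,1/2]$ with the following property. Assume that $\partial_t(U-Y)=\dv A(\nabla U)$ in $Q_1$, that $|\nabla Y|_{1/2}\leq\eta$ in $Q_1$, and that $[\nabla U-\xi]_{p,Q_1}\leq\eta$ for a unit vector $\xi$. Then $|\nabla U|\geq1/2$ a.e.\ in $Q_{1/2}$.
\end{lemma}

For $\Lambda\geq2$ and a point $z$, we say that the gradient is bounded, respectively flat, at radius $r$ if
\begin{itemize}
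\item[$(B_r)$] $[\nabla U]_{p,Q_r^\Lambda(z)}\leq\Lambda$,
\item[$(F_r)$] $[\nabla U-\xi]_{p,Q_r^{|\xi|}(z)}\leq\eta|\xi|$ for some $\xi\in\R^d$ with $|\xi|\geq\Lambda/2$.
\end{itemize}

\begin{lemma}\label{step}
If $\eta$ is small enough, there is $\varrho\in(0,1/2)$ such that the following holds for every $K\geq1$ and every $\Lambda\geq\Lambda_0(K)$. Assume that $\partial_t(U-Z)=\dv(A(\nabla U)-\nabla Z)$ in $Q_r(z)$ and $[\nabla Z]_{p,Q_r(z)}\leq K$. If $(B_r)$ or $(F_r)$ holds, then $(B_{\varrho r})$ or $(F_{\varrho r})$ holds.
\end{lemma}

We fix such $\eta$ and $\varrho$ and return to \eqref{micro}. Let $\Gamma(z)$ be the event that, for some integer $\lambda\geq1$,
\[|\nabla U|\geq\lambda/4\quad\text{a.e.\ in }Q_{1/4}^\lambda(z).\]
We define the waiting time
\[N(t,x)=\min\{j\in\mathbb{N}:\ t\leq j\text{ or }\Gamma(t-j+1,x)\text{ occurs}\}\geq1.\]

\begin{proposition}\label{wait}
For every $q<\infty$ we have $\E[\one_{\Omega_L}N(z)^q]\leq C_q$, uniformly in $z$, $S$ and large $L$.
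\end{proposition}
\begin{proof}
We may assume $x=0$.

\emph{Step 1: descent to radius one.} Let $r_j=\varrho^{-j}$ for $0\leq j\leq j_0$, where $j_0$ is the first index with $r_{j_0}\geq\sqrt S$. For fixed $t$, let $Z_j$ solve $dZ_j-\Delta Z_j\,dt=\rho*dW$, started from zero at time $t-r_j^2$. The noise is switched off at negative times. Then $U$ and $Z_j$ satisfy the equation of Lemma \ref{step} in $Q_{r_j}(t,0)$.

The field $\nabla Z_j$ is Gaussian with variance at most $\|\rho\|_2^2/2$. A shift by $h$ changes it by $\rho*\nabla y$, where $y$ solves the heat equation with source $h$ and therefore $\sup_t\|\nabla y\|_2\leq\|h\|_\HH$. By Young's inequality, $X_j:=[\nabla Z_j]_{p,Q_{r_j}(t,0)}$ thus has Lipschitz constant $\lesssim\min(r_j,L)^{-d/p}$. Since $S\leq L^{d+3}$, \eqref{gauss} gives $c,\gamma>0$ such that, for all large $K$,
\begin{equation}\label{tame}
\P(X_j>K)\leq2\exp(-cK^2r_j^\gamma).
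\end{equation}
Let $Y=\rho*(W-W(t-1))$. For $t\geq1$, the seminorm $X_0:=|\nabla Y|_{1/2}$ on $Q_1(t,0)$ is a.s.\ finite and its law does not depend on $t$ or $L$. We fix $K$ such that $\P(X_0>K)+\sum_{j\geq1}\P(X_j>K)\leq1/2$.

Assume that $X_j\leq K$ for $0\leq j\leq j_0$ and that
\begin{equation}\label{glob}
\int_0^t\!\!\int_{\T_L}|\nabla U|^p\leq\|\rho\|_2^2SL^d.
\end{equation}
Since $r_{j_0}\geq\sqrt S\geq L$, the mean of $|\nabla U|^p$ over $Q^\Lambda_{r_{j_0}}(t,0)$ is at most $C\Lambda^{p-2}$. We fix $\Lambda\geq\max(\Lambda_0(K),2K/\eta)$ so large that $(B_{r_{j_0}})$ follows. By Lemma \ref{step}, $(B_1)$ or $(F_1)$ holds at $(t,0)$. In the second case, Lemma \ref{flat} and \eqref{scal} show that $\Gamma(t,0)$ occurs.

\emph{Step 2: a shift of the noise in the bounded case.} We construct a deterministic $h$, supported in times $(t-1,t)$ and with $\|h\|_\HH\leq C$, such that $W+h\in\Gamma(t,0)$ whenever $W$ satisfies $(B_1)$ and $X_0\leq K$.

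Choose a smooth $\Psi$, vanishing outside a compact subset of $(-2,0]\times B_1$, with $\Psi=x_1$ in $Q_{1/2}$. Then $F=\partial_t\Psi-\dv A(\nabla\Psi)$ is bounded and vanishes in $Q_{1/2}$. The Fourier transform of $\rho$ is nonzero a.e. Hence the functions $\rho*k$ with $k\in C_c^\infty((-2,0)\times\R^d)$ approximate every element of this space in all Sobolev norms. For $\eta'>0$ we can therefore find $k$ with
\[\|\rho*k-F\|_{L^2}+\|\rho*k\|_{\mathcal{C}^2(Q_{1/2})}\leq\eta'.\]
For a large integer $\Theta$ with $2\Theta^{2-p}\leq\Lambda^{2-p}$ we set $h(t',x)=\Theta^{p-1}k(\Theta^{p-2}(t'-t),x)$.

Let $U_1$ and $U_2$ be the images of $U(W)$ and $U(W+h)$ under \eqref{scal} with $r=1$, $\lambda=\Theta$. By $(B_1)$,
\[\int_{-2}^0\int_{B_1}|\nabla U_1|^p\lesssim(\Lambda/\Theta)^2.\]
The function $y=U_2-U_1-\Psi$ vanishes at time $-2$ and solves
\[\partial_ty=\dv\big(A(\nabla U_2)-A(\nabla U_1+\nabla\Psi)+F_1\big)+\rho*k-F.\]
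Here $F_1=A(\nabla U_1+\nabla\Psi)-A(\nabla U_1)-A(\nabla\Psi)$ is supported in $B_1$ and is bounded by $C(|\nabla U_1|+|\nabla U_1|^{p-1})$. Testing with $y$ gives
\[\iint|\nabla y|^p\lesssim(\Lambda/\Theta)^{2/(p-1)}+\eta'^2.\]
So $\nabla U_2$ is close to the first unit vector in $L^p(Q_{1/2})$. The rescaled forcing of $U_2$, integrated from time $-1/4$, has a gradient with seminorm $\lesssim K/\Theta+\eta'$ in $Q_{1/2}$. For small $\eta'$ and large $\Theta$, Lemma \ref{flat} yields $|\nabla U_2|\geq1/2$ in $Q_{1/4}$, as required.

\emph{Step 3: repeated trials.} Let $n\in\mathbb{N}$, $t>n^2$ and $t_i=t-n^2+in$ for $1\leq i\leq n$. We apply Steps 1 and 2 at time $t_i$. Let $\mathcal{T}_i$ be the event that $X_j\leq K$ whenever $r_j^2\leq n$. It is independent of $\mathcal{F}_{t_i-n}$ and has probability at least $1/2$. Let $\mathcal{G}_i\in\mathcal{F}_{t_i}$ be the event that \eqref{glob} holds and $X_j\leq K$ for the remaining $j$. Set $\Gamma_i=\Gamma(t_i,0)\cup\mathcal{G}_i^c$.

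If $W\in\mathcal{T}_i$, then $W\in\Gamma_i$ or $W+h\in\Gamma_i$. By \eqref{CM}, applied conditionally on $\mathcal{F}_{t_i-n}$, the random variable $\pi=\P(\Gamma_i\,|\,\mathcal{F}_{t_i-n})$ satisfies $\pi+C\pi^{1/2}\geq1/2$. Thus $\pi\geq c_1>0$. If $N(t,0)>n^2$, none of the events $\Gamma(t_i,0)$ occurs, and \eqref{tame} gives
\[\P(\Omega_L\cap\{N(t,0)>n^2\})\leq(1-c_1)^n+Cn\exp(-cn^{\gamma/2}).\qedhere\]
\end{proof}

We fix a mollifier $\chi\in C_c^\infty(B_{1/16})$ and exponents $\sigma\in(1,p')$ and $q$ with $1/\sigma=1/q+1/p'$. We set
\[g^h=\nabla\chi*w^h,\qquad M^h(t,x)=\sup_{\tau>0}\frac1\tau\int_{t-\tau}^t\int_{B_{1/4}(x)}(m^h+|f^h|).\]
By the maximal inequality in time, $M^h$ is controlled in $L^{p'}$ by $m^h+|f^h|$. The next estimate replaces ellipticity.

\begin{corollary}\label{osc}
Almost surely, for all $h\in\HH$ and almost all $(t,x)$,
\[|g^h(t,x)|\lesssim\inf_b\int_{B_{1/8}(x)}|w^h(t)-b|\lesssim N(t,x)M^h(t,x).\]
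Consequently, $\int_D|w^h-\chi*w^h|\,dx\lesssim\int_{D+B_1}NM^h\,dx$ for measurable sets $D$.
\end{corollary}
\begin{proof}
Only the second inequality needs an argument. If $t\leq N$, we apply Lemma \ref{lin}\,(ii) with $t'=0$, $b=0$ and a cutoff between $B_{1/8}(x)$ and $B_{1/4}(x)$. Otherwise, $|\nabla U|\geq\lambda/4$ in a cylinder $Q\subset(t-N,t)\times B_{1/4}(x)$ of radius $1/4$ and duration $\lambda^{2-p}/16$. By Lemma \ref{lin}\,(iii) and Poincar\'e's inequality, there is a set of times $t'$ of positive measure for which
\[\inf_b\int_{B_{1/4}(x)}|w^h(t')-b|\lesssim\lambda^{p-2}\iint_Q|\nabla w^h|\lesssim\iint_Qm^h.\]
We then apply Lemma \ref{lin}\,(ii) from such a time.
\end{proof}

\section{The stationary gradient field}
In Sections 4--6 we take $S=TL^2$. We realize all noises as restrictions of one white noise $W$ on $\R\times\R^d$, identifying $\T_L$ with $[-L/2,L/2)^d$. The shifts $\tau_zW=W(z+\cdot)$ act ergodically. A random field $G$ is called stationary if $G(z+\cdot,W)=G(\cdot,\tau_zW)$ a.s.\ for every $z$.

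\begin{proposition}\label{stat}
There is a stationary field $G$ with $\E|G|^p<\infty$, independent of $T$, such that
\[\lim_{L\to\infty}\E\fint_{(0,S)\times B_{L/4}}|\nabla U-G|^p=0.\]
\end{proposition}
\begin{proof}
We let $U$ run up to time $2S$. Let $R=S^{1/(d+2)}$ and let $\chi_R$ be the dilation of $\chi$ by $R$. The variable $\chi_R*U(t,x)$ is centered and, by \eqref{lip}, has Lipschitz constant $\lesssim\sqrt S R^{-d/2}=R$. Moreover, $\|U-\chi_R*U\|_p\lesssim R\|\nabla U\|_p$. Hence \eqref{energy} and \eqref{gauss} give
\begin{equation}\label{sub}
\E\fint_0^{2S}\!\!\fint_{\T_L}|U|^p\lesssim R^p\lesssim L^{2p/3}.
\end{equation}
For $z=(t,x)$, let $U^{\ell,z}$ be the solution on the torus $x+[-\ell/2,\ell/2)^d$, started from zero at time $t-\ell^2$. Define the stationary fields
\[G_\ell(z)=\fint_{Q_{\ell/8}}\nabla U^{\ell,z-z'}(z)\,dz'.\]
Let $L^{3/4}\leq\ell\leq L^{7/8}$ and $z\in(\ell^2,S+\ell^2)\times B_{L/4+\ell}$. In $Q_{\ell/4}(z)$, the functions $U$ and $U^{\ell,z}$ are driven by the same noise. Testing the equation for $y=U-U^{\ell,z}$ with $y$ times a cutoff gives
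\[\fint_{Q_{\ell/8}(z)}|\nabla y|^p\lesssim\fint_{Q_{\ell/4}(z)}\Big(\frac{y^2}{\ell^2}+\frac{|y|}{\ell}(|\nabla U|+|\nabla U^{\ell,z}|)^{p-1}\Big).\]
We average over $z$ and use \eqref{energy} and \eqref{sub} for both solutions. By Jensen's inequality,
\begin{equation}\label{rate}
\E\fint_{(\ell^2,S)\times B_{L/4}}|\nabla U-G_\ell|^p\lesssim L^{2/3}/\ell\leq L^{-1/12}.
\end{equation}
For $T=1$, $U$ is a time translate of $U^{L,0}$. By stationarity and \eqref{rate},
\[\E|G_L-G_\ell|^p\leq\fint_{Q_{L/8}}\E|\nabla U^{L,0}-G_\ell|^p\lesssim L^{-1/12}.\]
Thus $G_{\ell_j}$ converges in $L^p$ to a stationary field $G$ along $\ell_j=2^{(8/7)^j}$. For large $L$, the interval $[L^{3/4},L^{7/8}]$ contains some $\ell_j$. The assertion follows from \eqref{rate}, since the times in $(0,\ell^2)$ are negligible by \eqref{energy}.
\end{proof}

We will observe $U$ from a random point $z_L$, independent of the noise and uniformly distributed in $(0,S)\times B_{L/8}$. We take all $z_L$ as dilations of one random variable, and we rename the recentered noise $W$. Quantities recentered at $z_L$ carry the index $L$ and are extended by zero beyond the time horizon. Proposition \ref{stat} then says that
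\begin{equation}\label{loc}
\nabla U_L\to G(W)\quad\text{in }L^p(\Omega\times Q)\text{ for every bounded }Q\subset\R^{1+d}.
\end{equation}

\section{Stability of the linearization}
The convergence \eqref{loc} does not by itself pass to derivatives, because the linearized energy might concentrate where the gradient vanishes. The following lemma excludes this. The selection of a scale in its proof is a standard device of quantitative differentiation.

\begin{lemma}\label{unif}
Let $\|h\|_\HH+\int_0^S\|h\|_2\,dt\leq K$. Then, uniformly in $L$, $S$ and $h$,
\[\lim_{\delta\to0}\E\,\Big\|v^h-\frac{V(\nabla U(W+\delta h))-V(\nabla U(W))}{\delta}\Big\|_{L^2(\Sigma)}^2=0.\]
\end{lemma}
\begin{proof}
Fix a path $W$, and for $\theta\in[0,1]$ set $U_\theta=U(W+\theta h)$ and $V_\theta=V(\nabla U_\theta)$. By \eqref{lip} these curves are Lipschitz, with derivatives $w_\theta$ and $v_\theta$, and $\|v_\theta\|\lesssim K$. Norms in this proof are taken in $L^2(\Sigma)$, and constants may depend on $K$.

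Define $\mathsf{b}$ by $\mathsf{b}(V(\xi),V(\xi'))=(A(\xi)-A(\xi'))\cdot(\xi-\xi')$. Then $c_0|y-y'|^2\leq\mathsf{b}(y,y')\leq C|y-y'|^2$. For $y\neq0$ let $\mathsf{q}_y(v)=\lim_{\delta\to0}\delta^{-2}\mathsf{b}(y,y+\delta v)$, and let $\mathsf{q}_0(v)=c_0|v|^2$. These are quadratic forms. By homogeneity and smoothness away from zero, $|y'-y|\leq\mu|y|$ with $\mu\leq1/2$ implies
\begin{equation}\label{taylor}
|\mathsf{q}_{y'}(v)-\mathsf{q}_y(v)|\lesssim\mu|v|^2,\qquad|\mathsf{b}(y,y')-\mathsf{q}_y(y'-y)|\lesssim\mu|y'-y|^2.
\end{equation}

\emph{Step 1: comparison of two energies.} For $I=[\theta_0,\theta_1]$ let $w_I$, $v_I$ be the means of $w_\theta$, $v_\theta$ over $I$. Set $y_I=V_{\theta_0}$ and $\mathsf{b}_I=|I|^{-2}\mathsf{b}(V_{\theta_0},V_{\theta_1})$. The energy identity for $U_{\theta_1}-U_{\theta_0}$ reads
\[\tfrac12\int_{\T_L}w_I(S)^2+\int_\Sigma\mathsf{b}_I=\int_\Sigma f^hw_I.\]
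Shrinking $I$ and using Fatou's lemma, we get for a.e.\ $\theta$
\[\tfrac12\int_{\T_L}w_\theta(S)^2+\int_\Sigma\mathsf{q}_{V_\theta}(v_\theta)\leq\int_\Sigma f^hw_\theta.\]
We average over $I$ and apply Jensen's inequality to the first term. This yields
\begin{equation}\label{two}
\int_\Sigma\fint_I\mathsf{q}_{V_\theta}(v_\theta)\,d\theta\leq\int_\Sigma\mathsf{b}_I.
\end{equation}

\emph{Step 2: a pointwise inequality.} Fix a small $\mu>0$. We call $I$ singular at a point of $\Sigma$ if $|I||v_I|>\mu^2|y_I|$ there. We claim that, a.e.\ in $\Sigma$,
\begin{equation}\label{point}
c\fint_I|v_\theta-v_I|^2\,d\theta\leq\fint_I\mathsf{q}_{V_\theta}(v_\theta)\,d\theta-\mathsf{b}_I+C(\mu+\one_{\{I\text{ singular}\}})|v_I|^2.
\end{equation}
Let $a^2=\fint_I|v_\theta|^2$. For singular $I$, the claim follows from $\mathsf{q}_y(v)\geq c_0|v|^2$ and $\mathsf{b}_I\leq C|v_I|^2$. If $I$ is not singular and $|I|a>\mu|y_I|$, then $|v_I|\leq\mu a$, so $\mathsf{b}_I\leq c_0a^2/2$ and the claim follows again. If $|I|a\leq\mu|y_I|$, then $|V_\theta-y_I|\leq\mu|y_I|$ on $I$. In this case we use \eqref{taylor} together with
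\[\fint_I\mathsf{q}_{y_I}(v_\theta)\,d\theta=\mathsf{q}_{y_I}(v_I)+\fint_I\mathsf{q}_{y_I}(v_\theta-v_I)\,d\theta.\]

Let $v^{(j)}$ be the step function equal to $v_I$ on each dyadic interval $I$ of length $2^{-j}$. Summing \eqref{point} and using \eqref{two}, we obtain
\begin{equation}\label{sum}
\int_0^1\|v_\theta-v_\theta^{(j)}\|^2\,d\theta\lesssim\mu+\mathcal{S}_j,\qquad\mathcal{S}_j:=\sum_{|I|=2^{-j}}|I|\int_\Sigma|v_I|^2\one_{\{I\text{ singular}\}}.
\end{equation}

\emph{Step 3: choice of a scale.} Let $k,n\in\mathbb{N}$. By orthogonality there is $j\in\{0,k,\dots,(n-1)k\}$ with $\int_0^1\|v^{(j+k)}-v^{(j)}\|^2\,d\theta\lesssim1/n$. Fix a point of $\Sigma$ and a dyadic interval $P$ of length $2^{-j}$. Let $\beta^2$ be the mean of $|v_I-v_P|^2$ over its $2^k$ subintervals $I$ of length $2^{-j-k}$.

If $\beta>2^{-k}|v_P|$, the mean of $|v_I|^2$ is at most $(4^k+1)\beta^2$. Otherwise, $|v_I|\leq2|v_P|$ for each $I$, and the subinterval $I$ with index $i\in\{0,\dots,2^k-1\}$ satisfies
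\[\big|y_I-y_P-i|I|v_P\big|\leq|P|\beta\leq|I||v_P|.\]
If this $I$ is singular, then $|y_P+i|I|v_P|\leq(2\mu^{-2}+1)|I||v_P|$ and $v_P\neq0$. This is possible for at most $4\mu^{-2}+3$ values of $i$. Altogether,
\[\mathcal{S}_{j+k}\lesssim\mu^{-2}2^{-k}+4^k/n.\]

We choose first $k$ and then $n$ so that the right-hand side is at most $\mu$. Since the maps $v\mapsto v^{(j)}$ are nested orthogonal projections, \eqref{sum} gives $\int_0^1\|v_\theta-v^{(nk)}_\theta\|^2\,d\theta\lesssim\mu$. Here $nk$ depends only on $\mu$. It follows that, for $\delta\leq1/2$,
\[\int_0^{1/2}\|v_\theta-\delta^{-1}(V_{\theta+\delta}-V_\theta)\|^2\,d\theta\lesssim\mu+2^{nk}\delta.\]
The integrand is $F(W+\theta h)$, where $F$ is the bounded random variable in the statement. By \eqref{CM}, $\E F(W)\lesssim(\E F(W+\theta h))^{1/2}$. Averaging over $\theta$ concludes the proof.
\end{proof}

\begin{proposition}\label{stab}
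For $h\in C_c^\infty(\R^{1+d})$, the fields $v_L^h$, $J_L^h$, $g_L^h$, $M_L^h$ converge as $L\to\infty$ on $\Omega\times Q$, for every bounded $Q$. The convergence holds in $L^2$ for $v^h_L$ and in $L^{p'}$ for the others. The limits $v_\infty^h,J_\infty^h,g_\infty^h,M_\infty^h$ are functions of $W$. The first three are linear in $h$, the last one is sublinear, and each of them satisfies
\begin{equation}\label{cov}
X^h(z+\cdot,W)=X^{h(z+\cdot)}(\cdot,\tau_zW).
\end{equation}
\end{proposition}
\begin{proof}
With probability tending to one, a fixed neighborhood of the support of $h$ lies in the recentered box. For fixed $\delta$, the difference quotient of $V(\nabla U_L)$ converges to that of $V(G)$ in probability in $L^2(Q)$, by \eqref{loc} and \eqref{CM}. By \eqref{lip}, it also converges in $L^2(\Omega\times Q)$. Lemma \ref{unif} allows us to exchange the limits, so that
\[v_L^h\to v_\infty^h:=\lim_{\delta\to0}\delta^{-1}\big(V(G(W+\delta h))-V(G(W))\big).\]
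This formula gives \eqref{cov} for $v_\infty^h$. The convergence of $J_L^h=\mathcal{A}'(V(\nabla U_L))v_L^h$ and of $m_L^h$ follows from \eqref{loc}. Finally, $g_L^h=\nabla\chi*\int_{-\infty}^t(\dv J_L^h+f^h)$ and $M_L^h$ depend continuously on these fields, which vanish at times before the support of $h$.
\end{proof}

\section{Homogenization of the linearized equation}
We follow Tartar's method of oscillating test functions \cite{Ta}. Our test functions are themselves derivatives of $U$, so that Lemma \ref{lin} applies to their differences with $w^h$. Let $e_1,\dots,e_d$ be the standard basis of $\R^d$.

\begin{lemma}\label{corr}
There are a matrix $\mathbf{a}$ and functions $k_R^i\in C_c^\infty(\R^{1+d})$, $R\in\mathbb{N}$, $1\leq i\leq d$, with $|k_R^i|\leq R^{-2}$ and the following properties. For $h=k_R^i$,
\[\E\fint_{Q_{2R}}\big(|v_\infty^h|^2+(M_\infty^h)^{p'}\big)\leq C,\]
and for every $\psi\in C_c^\infty(Q_1)$,
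\[\iint(g_\infty^h,J_\infty^h)(R^2t,Rx)\,\psi(t,x)\to(e_i,\mathbf{a}e_i)\iint\psi\quad\text{in }L^1(\Omega)\text{ as }R\to\infty.\]
\end{lemma}
\begin{proof}
We omit the index $\infty$. Let $\mathcal{N}_Q(h)$ be the sum of the normalized norms on $\Omega\times Q$ of $v^h$ in $L^2$, of $J^h$ and $M^h$ in $L^{p'}$, and of $g^h$ in $L^\sigma$. This is a seminorm, and $\mathcal{N}_Q(h(z+\cdot))=\mathcal{N}_{z+Q}(h)$ by \eqref{cov}.

Fix $i$ and a small $\tau\in(0,1)$. Let $\varphi\in C_c^\infty(B_2)$ be equal to $x_i$ in $B_1$, and let $\alpha\in C_c^\infty(-\tau,0)$ be nonnegative with integral one. Set
\[h_\ell(t,x)=\ell^{-1}\alpha(t/\ell^2)\varphi(x/\ell),\qquad\Sigma_\ell=(-\ell^2,2\ell^2)\times B_{2\ell}.\]
By \eqref{Jm}, $\iint|v^{h_\ell}|^2\lesssim\ell^{d+2}$, uniformly in $\tau$. Together with the maximal inequality, this bounds $J^{h_\ell}$ and $M^{h_\ell}$. Corollary \ref{osc}, Proposition \ref{wait} and Fatou's lemma as $L\to\infty$ then bound $g^{h_\ell}$. Thus $\mathcal{N}_{\Sigma_\ell}(h_\ell)\leq C$ for large $\ell$.

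Let $\omega\in C_c^\infty((0,\tau)\times B_{1/2})$ be a product of probability densities in time and in space, the latter independent of $\tau$. Set
\[\omega_\ell(t,x)=\ell^{-d-2}\omega(t/\ell^2,x/\ell),\qquad\tilde h_\ell=\int h_\ell(z+\cdot)\,\omega_\ell(z)\,dz.\]
For a fixed bounded $Q$, a fixed $z'$ and large $\ell$, the triangle inequality gives
\[\mathcal{N}_Q(\tilde h_\ell)\leq C_\tau,\qquad\mathcal{N}_Q(\tilde h_\ell(z'+\cdot)-\tilde h_\ell)=O(1/\ell).\]
Along a subsequence, $(g^{\tilde h_\ell},J^{\tilde h_\ell})$ therefore converges weakly in $L^\sigma(\Omega\times Q)$ for every $Q$. By \eqref{cov}, the limit $(\bar g_i,\bar J_i)$ is stationary.

For $t>0$ and $|x|\leq3\ell/4$ we have
\[g^{h_\ell}=e_i+\nabla\chi*\int_{-\tau\ell^2}^t\dv J^{h_\ell}.\]
We integrate against a bounded translate of $\omega_\ell$ and move both derivatives onto the weight. By the Cauchy--Schwarz inequality,
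\[|\E\bar g_i-e_i|\lesssim\limsup_{\ell\to\infty}\ell^{-d-2}\,\E\int_{-\tau\ell^2}^{2\tau\ell^2}\!\int_{B_\ell}|G|^{(p-2)/2}|v^{h_\ell}|\lesssim\sqrt\tau.\]
We fix $\tau$ so small that the vectors $\E\bar g_i$ are linearly independent. After taking linear combinations we may assume $\E\bar g_i=e_i$, and we define $\mathbf{a}e_i=\E\bar J_i$.

For fixed $R$, Mazur's lemma provides a convex combination $k_R^i$ of the corresponding directions, with all $\ell$ as large as we wish, such that
\[\E\fint_{Q_R}\big|(g^{k_R^i},J^{k_R^i})-(\bar g_i,\bar J_i)\big|\leq1/R.\]
We may also assume $\mathcal{N}_{Q_{2R}}(k_R^i)\leq C$ and $|k_R^i|\leq R^{-2}$. The mean ergodic theorem for $(\bar g_i,\bar J_i)$ completes the proof.
\end{proof}

The next lemma is deterministic. Its proof uses truncations in the manner of \cite{BM}, because the integrability of the fields is too low for the usual div-curl argument.

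\begin{lemma}\label{divcurl}
Consider a sequence of realizations of \eqref{micro} for which Lemma \ref{lin} and Corollary \ref{osc} hold. For each of them let a cylinder $Q_{2R}(z)$ and directions $h^0,\dots,h^d$ be given, with $R\to\infty$ and $R/L\to0$. Assume that, for all $i$,
\[\fint_{Q_{2R}(z)}\big(|\nabla U|^p+N^q+|v^{h^i}|^2+(M^{h^i})^{p'}\big)\leq K,\qquad R\fint_{Q_{2R}(z)}|f^{h^i}|\to0.\]
Rescale $Q_R(z)$ to $Q_1$. If $(g^{h^i},J^{h^i})\to(e_i,\mathbf{a}e_i)$ in $\mathcal{D}'(Q_1)$ for $1\leq i\leq d$, then $J^{h^0}-\mathbf{a}g^{h^0}\to0$ in $\mathcal{D}'(Q_1)$.
\end{lemma}
\begin{proof}
We rescale $w^{h^i}$ by \eqref{scal} with $\lambda=1$, $r=R$. This preserves Lemma \ref{lin}\,(i), and the rescaled sources tend to zero in $L^1(Q_1)$. The fluxes are bounded in $L^{p'}$. By Corollary \ref{osc}, each $w^{h^i}$ differs by $o(1)$ in $L^1$ from its mollification, whose gradient $g^{h^i}$ is bounded in $L^\sigma$.

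By the Aubin--Lions--Simon lemma \cite{Si}, we may pass to a subsequence and subtract constants so that $w^{h^i}$ converges in $L^1(Q_1)$. For $i\geq1$, the limit has gradient $e_i$ and time derivative zero, so we may take it to be $x_i$. For $i=0$ we obtain $\bar w$ and weak limits $\nabla\bar w$ of $g^{h^0}$ and $\bar J$ of $J^{h^0}$, with $\partial_t\bar w=\dv\bar J$. We may also assume that $|\nabla U|^p+\sum_i|v^{h^i}|^2$ converges weakly-$*$ to a measure. It suffices to show $\bar J=\mathbf{a}\nabla\bar w$.

Almost every $z_0$ is a Lebesgue point of $\nabla\bar w$ and $\bar J$ at which this measure has finite upper density. Fix such a point and let $\xi=\nabla\bar w(z_0)$. By the parabolic Poincar\'e inequality there are constants $b_r$ with
\[\fint_{Q_r(z_0)}|\bar w-\xi\cdot x-b_r|\lesssim r\fint_{Q_r(z_0)}\big(|\nabla\bar w-\xi|+|\bar J-\bar J(z_0)|\big)=o(r).\]
Let $w,v,J$ belong to the direction $h^0-\sum_i\xi_ih^i$. We apply Lemma \ref{lin}\,(i) with $k=\mu r$ and a cutoff in $Q_r(z_0)$ that equals one on a subcylinder $Q'$ of comparable size. With $E=\{|w-b_r|<\mu r\}$ and constants depending on $z_0$, we get for small $r$
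\[\limsup\fint_{Q'}\one_E|v|^2\lesssim\mu,\qquad\limsup\fint_{Q'}\one_{E^c}\leq o_r(1)/\mu.\]
We use $|J|\lesssim|\nabla U|^{(p-2)/2}|v|$ and H\"older's inequality on $E$ and on $E^c$:
\[\Big|\fint_{Q'}\bar J-\mathbf{a}\xi\Big|\leq\limsup\fint_{Q'}|J|\lesssim\mu^{1/2}+(o_r(1)/\mu)^{1/p}.\]
Letting $r\to0$ and then $\mu\to0$ gives $\bar J(z_0)=\mathbf{a}\xi$.
\end{proof}

\begin{theorem}\label{hom}
For every Lipschitz function $\Phi:[0,T]\times\T^d\to\R^d$,
\[\sup_{\|h\|_\HH^2\leq L^d}\ \sup_{t_0\leq T}\Big|\fint_\Sigma\one_{\{t<t_0L^2\}}(J^h-\mathbf{a}g^h)\cdot\Phi(t/L^2,x/L)\Big|\to0\]
in probability as $L\to\infty$.
\end{theorem}
\begin{proof}
On $\Omega_L$ and for $\|h\|_\HH^2\leq L^d$, \eqref{Jm} and Corollary \ref{osc} give
\begin{equation}\label{bounds}
\fint_\Sigma\big(|v^h|^2+(M^h)^{p'}+L^2|f^h|^2\big)\lesssim1,\qquad[J^h]_{\sigma,\Sigma}+[g^h]_{\sigma,\Sigma}\lesssim[N]_{q,\Sigma}.
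\end{equation}
By Proposition \ref{stab} and \eqref{loc}, we can choose $R=R(L)\to\infty$ so slowly that $R/L\to0$, that $\E\fint_{Q_{2R}}|\nabla U_L|^p\leq C$, and that Lemma \ref{corr} remains true with the index $L$ in place of $\infty$. By translation invariance on the torus, the same holds when the center $z$ is uniformly distributed in all of $\Sigma$. Fix $\psi\in C_c^\infty(Q_1)$ with integral one and set
\[\mathcal{E}^h(z)=\iint(J^h-\mathbf{a}g^h)(z+(R^2t,Rx))\,\psi(t,x).\]

Let $K$ be large. We call $(W,z)$ regular if two conditions hold. Firstly, the bound by $K$ in Lemma \ref{divcurl} holds for the directions $h^i=k_R^i(\cdot-z)$. Secondly, their rescaled fields $(g^{h^i},J^{h^i})$ lie within $\delta_L$ of $(e_i,\mathbf{a}e_i)$, in a metric defined by a countable dense set of test functions. If $\delta_L\to0$ slowly enough, then by Proposition \ref{wait} and Markov's inequality $(W,z)$ is regular with probability at least $1-C/K-o(1)$.

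Lemma \ref{divcurl}, used by contradiction, shows that $\mathcal{E}^h(z)\to0$ uniformly over all regular $(W,z)$ and all $h$ with
\[\fint_{Q_{2R}(z)}\big(|v^h|^2+(M^h)^{p'}+L^2|f^h|^2\big)\leq K.\]
By \eqref{bounds}, for each $h$ this condition fails on a fraction at most $C/K$ of $\Sigma$. On the exceptional sets we use H\"older's inequality and the $L^\sigma$-bound in \eqref{bounds}. We obtain
\[\limsup_{L\to\infty}\E\Big[\one_{\Omega_L}\sup_h\fint_\Sigma|\mathcal{E}^h|\Big]\lesssim K^{-(1-1/\sigma)},\]
and $K$ is arbitrary. Finally, since $R/L\to0$, the $L^\sigma$-bound allows us to replace $J^h-\mathbf{a}g^h$ by $\mathcal{E}^h$ in the statement, with an error that tends to zero in probability, uniformly in $h$ and $t_0$.
\end{proof}

\section{Convergence to the stochastic heat equation}
\begin{theorem}\label{main}
Let $p>2$, $d\geq1$ and $\kappa_\eps=\eps^{d(p-2)/2}$. There is a symmetric positive definite matrix $\bar a=\bar a(d,p,\rho)$ with the following property. For every $T$, every $s>d/2$ and every $\mathcal{F}_0$-measurable $u_0\in L^1(\Omega\times\T^d)$, the solutions $u_\eps$ of \eqref{eq} and $u$ of \eqref{she} satisfy
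\[\lim_{\eps\to0}\E\sup_{t\in[0,T]}\|u_\eps(t)-u(t)\|_{H^{-s}(\T^d)}=0.\]
If $\rho$ is radial, then $\bar a$ is a multiple of the identity.
\end{theorem}
\begin{proof}
Let $\bar a$ be the symmetric part of $\mathbf{a}$. In Steps 1--3 we assume $u_0=0$.

\emph{Step 1: Fourier modes.} We return to the original variables. For $h$ in the unit ball of $L^2((0,T)\times\T^d)$, let $w=D_hu_\eps$. Then $w(t,x)=L^{-1}w^{\tilde h}(L^2t,Lx)$ with $\|\tilde h\|_\HH^2\leq L^d$. The corresponding rescaled fields satisfy
\[\partial_tw=\dv J+\rho_\eps*h,\qquad g=\nabla\chi_\eps*w,\qquad\|w(t)\|_2\lesssim1.\]
Let $e$ be $\cos(2\pi k\cdot x)$ or $\sin(2\pi k\cdot x)$ with $k\in\mathbb{Z}^d$. Set $\lambda_k=4\pi^2\bar ak\cdot k$ and $\varphi(t',x)=\exp(-\lambda_k(t-t'))e(x)$. Testing with $\varphi$ gives
\begin{equation}\label{mode}
(w(t),e)-\int_0^t(h,\varphi)=\int_0^t\big(\lambda_k(w-\chi_\eps*w,\varphi)+(\rho_\eps*h-h,\varphi)-(J-\mathbf{a}g,\nabla\varphi)\big).
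\end{equation}
The first two terms on the right are $O(\eps)$. By Theorem \ref{hom}, the right-hand side tends to zero in probability, uniformly in $h$ and $t$. The left-hand side is bounded and equals $D_hX$ for the centered variable
\[X=(u_\eps(t),e)-\int_0^t(\varphi,dW).\]
Hence $\E X^2\to0$ by \eqref{gauss}.

\emph{Step 2: positivity of $\bar a$.} Take $h=\one_{(0,1)}(t)\,e(x)$ with $k\neq0$. By \eqref{bounds} and Proposition \ref{wait}, $\iint|g|\leq C$ with probability at least $1/2$, where $C$ does not depend on $k$. Since $g=\nabla\chi_\eps*w$, passing to the limit in \eqref{mode} yields
\[|k|\int_0^1\!\!\int_0^t\exp(-\lambda_k(t-t'))\,dt'\,dt\leq C.\]
Thus $\lambda_k\to\infty$ as $|k|\to\infty$. If $\bar a$ had an eigenvalue $\leq0$, then $\lambda_k$ would be bounded above for $k$ within distance $\sqrt d$ of a corresponding eigenline. So $\bar a$ is positive definite, and Step 1 identifies the limit of each mode with that of $u$.

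\emph{Step 3: uniformity in time.} By \eqref{energy}, \eqref{lip} and \eqref{gauss}, the variable $[\nabla U]_{p,\Sigma}$ has bounded moments of all orders. By \eqref{Jm}, so has $\sup_h\|J\|_{L^{p'}}$. The equation for $w$ gives
\[|(w(t)-w(t'),e)|\lesssim\min\big\{1,\ (1+|k|)|t-t'|^{1/p}(1+\|J\|_{L^{p'}})\big\}.\]
By \eqref{gauss}, for $0<\vartheta<\min(1,s-d/2)$ and all $n$,
\[\|(u_\eps(t)-u_\eps(t'),e)\|_{L^n(\Omega)}\leq C_{n,\vartheta}(1+|k|)^\vartheta|t-t'|^{\vartheta/p}.\]
The same estimate holds for $u$. By Kolmogorov's criterion, a H\"older norm in time of each mode has second moment $\lesssim(1+|k|)^{2\vartheta}$. Together with Step 1 and dominated convergence in $k$, this gives $u_\eps\to u$ in $L^2(\Omega;\mathcal{C}([0,T];H^{-s}))$.

If $\rho$ is radial, the law of $u_\eps$ is invariant under reflections and permutations of the coordinates. The same then holds for $u$, so $\bar a$ is scalar.

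\emph{Step 4: initial data.} Let $u_0$ be smooth and deterministic, and let $u_\eps^0$ be the solution with zero initial datum. For $\tau\in(0,1)$ set $h=\tau^{-1}\one_{(0,\tau)}u_0$ and
\[w_1=u_\eps-u_\eps^0,\qquad w_2=u_\eps^0(W+h)-u_\eps^0.\]
Let $F_1,F_2$ be the corresponding differences of fluxes. The energy estimate gives $\|w_j(t)\|_2\leq\|u_0\|_2$ and $\iint F_j\cdot\nabla w_j\leq\|u_0\|_2^2$. By \eqref{AV},
\[|F_j|^2\lesssim\big(|\eps^{d/2}\nabla u_\eps^0|+|\eps^{d/2}\nabla w_j|\big)^{p-2}F_j\cdot\nabla w_j,\qquad\iint|\eps^{d/2}\nabla w_j|^p\lesssim\eps^d\|u_0\|_2^2.\]
Moreover, $\E\int_0^\tau\!\int|\eps^{d/2}\nabla u_\eps^0|^p\lesssim\tau$ by \eqref{energy}. Hence $\limsup_\eps\E\int_0^\tau\!\int|F_j|\lesssim\sqrt\tau\|u_0\|_2$. Since $\|w_j(t)-u_0\|_2^2\leq2(u_0-w_j(t),u_0)$, testing the equations with $u_0$ shows that
\[\limsup_{\eps\to0}\E\Big[\sup_{t\leq\tau}\|w_1(t)-u_0\|_2^2+\|w_2(\tau)-u_0\|_2^2\Big]\leq C(u_0)\sqrt\tau.\]
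After time $\tau$, the norm $\|w_1-w_2\|_2$ does not increase. By Step 3 and \eqref{CM}, $w_2$ converges in $L^1(\Omega;\mathcal{C}([0,T];H^{-s}))$ to the solution of $\partial_tw=\dv(\bar a\nabla w)+h$, $w(0)=0$. Letting $\tau\to0$ proves the theorem for smooth $u_0$.

Both \eqref{eq} and \eqref{she} are contractions in $L^1(\T^d)$, which embeds into $H^{-s}$. So the result extends to deterministic $u_0\in L^1(\T^d)$. For random $u_0$ we condition on $\mathcal{F}_0$ and use dominated convergence.
\end{proof}

\begin{remark}\label{nu}
If $\kappa_\eps=\nu^{p/2}\eps^{d(p-2)/2}$ with $\nu>0$, then $\nu^{1/2}u_\eps(\cdot/\nu)$ solves \eqref{eq} with $\nu=1$ and a rescaled Wiener process. The limit is therefore \eqref{she} with $\nu\bar a$ in place of $\bar a$. For radial $\rho$, one choice of $\nu$ gives $du-\Delta u\,dt=dW$.
\end{remark}

\section{Triviality without renormalization}
\begin{theorem}\label{triv}
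Let $p>2$, $d\geq1$, $\kappa_\eps=1$ and $u_0=0$. Then, for every $s>d/2$,
\[\lim_{\eps\to0}\sup_{t\in[0,T]}\E\|u_\eps(t)-(W(t),1)\|_{H^{-s}(\T^d)}^2=0.\]
\end{theorem}
\begin{proof}
By Remark \ref{nu}, $u_\eps(t,x)=\nu^{-1/2}L^{d/2-1}U(\nu L^2t,Lx)$ with $\nu=L^{d(p-2)/p}$. The time horizon $S=T\nu L^2$ is at most $L^{d+3}$ for large $L$, so Section 3 applies.

Let $h$ be in the unit ball of $L^2((0,T)\times\T^d)$ and $w=D_hu_\eps$. The corresponding direction $\tilde h$ lies in the unit ball of $\HH$. On $\Omega_L$, \eqref{Jm} gives $[M^{\tilde h}]_{p',\Sigma}\lesssim L^{-d/2}$. By Corollary \ref{osc} and Poincar\'e's inequality on $\T_L$, the function $\beta(t)=\inf_b\|w(t)-b\|_1$ satisfies
\[\int_0^T\beta(t)\,dt\lesssim\nu^{-1/2}[N]_{q,\Sigma}.\]
Lemma \ref{lin}\,(ii) with $\zeta=1$ gives $\beta(t)\leq\beta(t')+\sqrt{t-t'}$ for almost all $t'<t$, and also for $t'=0$, where $\beta(0)=0$. Therefore, for every $\tau>0$,
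\[\operatorname*{ess\,sup}_t\beta(t)\lesssim\sqrt\tau+\tau^{-1}\nu^{-1/2}[N]_{q,\Sigma}.\]
For a nonconstant Fourier mode $e$, Proposition \ref{wait} now shows that the bounded variable $\sup_{h,t}|(w(t),e)|$ tends to zero in probability. By \eqref{gauss}, $\sup_t\E(u_\eps(t),e)^2\to0$. These variances are bounded uniformly in $e$, and $(u_\eps(t),1)=(W(t),1)$. Summing over the modes gives the result.
\end{proof}

\section{Appendix}
\subsection{Comparison with the deterministic equation}
We use the gradient estimate of DiBenedetto and Friedman (see \cite{DF} and \cite{DiB}, Chapters VIII and IX). If $\varphi$ is a weak solution of $\partial_t\varphi=\dv A(\nabla\varphi)$ in $Q_1$ with $[\nabla\varphi]_{p,Q_1}\leq K$, then $\nabla\varphi$ is bounded and $\alpha$-H\"older continuous on $\overline{Q_{1/2}}$, with constants depending only on $d$, $p$, $K$. Iterating such a comparison along intrinsic cylinders is standard in the deterministic theory (see, e.g., \cite{KM}).

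\begin{lemma}\label{comp}
There are $C_0\geq2$ and $\alpha,\gamma,r_*>0$ with the following property. Assume that $\partial_t(U-Y)=\dv(A(\nabla U)+F)$ in $Q_1$, that $[\nabla U]_{p,Q_1}\leq3$, and that $\fint_{Q_1}(|\nabla Y|^p+|F|^{p'})\leq\delta\leq1$. Set $\beta=1/(p(p-1))$. Then there is $\xi_*$ with $|\xi_*|\leq C_0$ such that
\begin{align}
[\nabla U-\xi_*]_{p,Q_r^\mu}&\lesssim r^\alpha+r^{-(d+2)/p}\delta^\beta&&\text{for }r\leq r_*,\ 1/2\leq\mu\leq C_0,\label{c1}\\
|\xi_*-\xi|&\lesssim\big([\nabla U-\xi]_{p,Q_1}+\delta^\beta\big)^\gamma&&\text{for }|\xi|\leq2.\label{c2}
\end{align}
\end{lemma}
\begin{proof}
Let $\varphi$ solve $\partial_t\varphi=\dv A(\nabla\varphi)$ with the same values as $U-Y$ on the parabolic boundary of $Q_1$. Testing with $U-Y-\varphi$ and using \eqref{AV} gives
\[\iint|\nabla(U-Y-\varphi)|^p\lesssim\iint\big(|A(\nabla U)-A(\nabla U-\nabla Y)|^{p'}+|F|^{p'}\big)\lesssim\delta^{1/(p-1)}.\]
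Thus $[\nabla U-\nabla\varphi]_{p,Q_1}\lesssim\delta^\beta$. We set $\xi_*=\nabla\varphi(0)$. Then \eqref{c1} follows from the H\"older continuity of $\nabla\varphi$. For \eqref{c2}, we optimize over $r\leq1/2$ in
\[|\xi_*-\xi|\lesssim r^\alpha+r^{-(d+2)/p}[\nabla\varphi-\xi]_{p,Q_1}.\qedhere\]
\end{proof}

\subsection{Proof of Lemma \ref{flat}}
Let $b=1/(2(p-1))$. Choose $\theta>0$ with $\theta\alpha+\theta(d+2)/p\leq b$, and set $a=\theta\alpha/(2+2\theta)\leq b$. For small $r_0$ let $r_{j+1}=r_j^{1+\theta}$. Fix $z\in Q_{1/2}$. We construct vectors $\xi_j$ with $\xi_0=\xi$ and
\[[\nabla U-\xi_j]_{p,Q_{r_j}(z)}\leq r_j^a,\qquad|\xi_{j+1}-\xi_j|\leq Cr_j^{a\gamma}.\]
We take $r_0$ so small that $C\sum_jr_j^{a\gamma}\leq1/2$. The first inequality holds for $j=0$ if $\eta$ is small in terms of $r_0$.

Given $\xi_j$, we apply Lemma \ref{comp} in $Q_{r_j}(z)$, rescaled with $\lambda=1$, with $F=0$ and with $Y$ replaced by $Y-\nabla Y(z)\cdot x$. We may take $\delta=r_j^{p/2}$, so that $\delta^\beta=r_j^b$. With $\xi_{j+1}=\xi_*$ and $r=r_j^\theta$, \eqref{c1} gives
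\[[\nabla U-\xi_{j+1}]_{p,Q_{r_{j+1}}(z)}\leq Cr_j^{\theta\alpha}\leq r_j^{\theta\alpha/2}=r_{j+1}^a\]
if $r_0$ is small, and \eqref{c2} gives the second inequality. At a Lebesgue point, $\nabla U(z)=\lim_j\xi_j$, and this vector lies within distance $1/2$ of $\xi$.\qed

\subsection{Proof of Lemma \ref{step}}
Let $\lambda=\Lambda$ if $(B_r)$ holds, and $\lambda=|\xi|$ otherwise. In both cases $\lambda\geq\Lambda/2\geq1$. We rescale $Q_r^\lambda(z)$ to $Q_1$. The mean of $|\nabla Z|^p$ over $Q_r^\lambda(z)$ is at most $\lambda^{p-2}K^p$. Therefore Lemma \ref{comp} applies with $\nabla Y=\nabla Z/\lambda$, $F=-\nabla Z/\lambda^{p-1}$ and $\delta=2K^p\lambda^{-2}$.

We choose $\eta$ so small that, in the flat case and for $\delta^\beta\leq\eta$, \eqref{c2} implies $|\xi_*|\geq1/2$. Next we choose $\varrho$ small, and then $\Lambda_0(K)$ large, so that $\delta^\beta\leq\eta$ and \eqref{c1} gives
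\[[\nabla U-\lambda\xi_*]_{p,Q_{\varrho r}^{\mu\lambda}(z)}\leq\eta\lambda/2\qquad\text{for }1/2\leq\mu\leq C_0\]
in the original variables.

If $\lambda|\xi_*|\geq\Lambda/2$, then $|\xi_*|\geq1/2$ in both cases. The choice $\mu=|\xi_*|$ gives $(F_{\varrho r})$. If $\lambda|\xi_*|<\Lambda/2$, then $\lambda\leq\Lambda$ in both cases. The choice $\mu=\Lambda/\lambda\in[1,2]$ gives
\[[\nabla U]_{p,Q^\Lambda_{\varrho r}(z)}\leq\Lambda/2+\eta\Lambda/2\leq\Lambda,\]
which is $(B_{\varrho r})$.\qed

\end{document}
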